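\documentclass[11pt,british]{amsart}
\usepackage{babel,amssymb,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sO}{\mathscr O}\newcommand{\sE}{\mathscr E}
\newcommand{\sK}{\mathscr K}\newcommand{\sM}{\mathscr M}
\newcommand{\wtilde}{\widetilde}
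\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\red}{red}

\title[Rational points in almost all fibres]{Rational points in almost all fibres lie on special subfamilies, via orbifold Hilbert irreducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Hilbert's irreducibility theorem, a finite cover of projective space over a number field has either a rational section or very few fibres with a rational point. For families of higher-dimensional varieties, analogues have been known only for particular families or under hyperbolicity assumptions.

We deduce an analogue for arbitrary families from Vojta's height inequality, a proof of which has recently been announced. Outside a set of fibres that is smaller than the set of all fibres by a power of the height, every rational point lies on one of finitely many subfamilies swept out by varieties that are special in the sense of Campana. As applications, we show that arithmetically surjective morphisms have special sections, and that almost no form of degree $d\ge 2n$ vanishes at a rational point of a given $n$-dimensional variety. The main ingredient is a Hilbert irreducibility theorem for orbifolds of general type.
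\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Solubility in families}

Kebekus, Pereira and Smeets \cite{KPS} used an orbifold Mordell theorem to construct a simply connected variety over a global function field that has no rational point and no Brauer--Manin obstruction. They point out that such varieties ought to be plentiful. Poonen and Voloch \cite{PV04}, for instance, predict that almost no hypersurface of general type over $\bQ$ has a rational point.

Statements of Bombieri--Lang type do not directly address this expectation. They say that the rational points of one variety are not dense, which leaves room for every member of a family to have a few. The underlying question is the following. Given a morphism $f:X\to\bP^N$ over a number field $k$, what geometry can be responsible for rational points in a substantial share of the fibres?

\subsection{Main result}

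The space $\bP^N(k)$ contains about $B^{(N+1)[k:\bQ]}$ points of absolute multiplicative height at most $B$. We call a subset of $\bP^N(k)$ \emph{sparse} if it contains only $O(B^{(N+1)[k:\bQ]-\delta})$ of them, for some $\delta>0$. Otherwise, we call it \emph{large}.

Our answer involves Campana's \emph{special} varieties \cite{Cam04}, whose definition is recalled in Section~\ref{ssec:special}. Points, rationally connected varieties and varieties of Kodaira dimension zero are special. Positive-dimensional varieties of general type are not.

\begin{defn}[Special subfamily]
Let $f:X\to\bP^N_k$ be a morphism. A closed subvariety $Z\subseteq X$ is a \emph{special subfamily} if there exist a $k$-variety $T$ with $T(k)$ Zariski dense, and a dominant rational map $Z\dashrightarrow T\times\bP^N$ over $\bP^N$ whose generic fibre is geometrically integral and special.
\end{defn}

If $T$ is a point, this says that the generic fibre of $Z\to\bP^N$ is geometrically integral and special, and we speak of a \emph{special section}. In general, the very general points of $T(\bC)$ parametrise special sections of $f_{\bC}$.

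\begin{thm}\label{thm:main}
Let $k$ be a number field, and assume Vojta's inequality over $k$, as stated in Hypothesis~\ref{hyp:vojta}. Let $f:X\to\bP^N_k$ be any morphism from a quasi-projective $k$-scheme, with $N\ge1$. Then there are finitely many special subfamilies $Z_1,\dots,Z_r\subseteq X$, possibly none, such that
\[
f\bigl(X(k)\setminus(Z_1\cup\dots\cup Z_r)\bigr)
\]
is sparse. In particular, if $f_{\bC}$ has no special section, then the fibres with a $k$-rational point form a sparse set.
\end{thm}

The theorem assumes nothing about the fibres of $f$ or about the heights of their points.

\begin{rem}[Status of the hypothesis]
A proof of Vojta's inequality with truncated counting function, in all dimensions, was announced in late 2026. The statement is reproduced in \cite[Thm.~3.2]{Ten} and in \cite{ATG}. We have not examined that proof, and therefore keep the inequality as an explicit hypothesis. All arithmetic results of this paper depend on it. It enters only in Section~\ref{sec:count}.
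\end{rem}

\begin{rem}[Special varieties do occur]
Almost all everywhere locally soluble Fano hypersurfaces of dimension at least three over $\bQ$ have rational points \cite{BLS}. A positive proportion of plane cubics have rational points \cite{Bha14}, although the generic plane cubic has none. The second example shows that ``special'' cannot be replaced by ``rationally connected'' in Theorem~\ref{thm:main}.
\end{rem}

\subsubsection{Earlier results}

For generically finite $f$, Theorem~\ref{thm:main} is the quantitative Hilbert irreducibility theorem of Cohen and Serre \cite[\S13.1]{Serre}, which is unconditional. Granville \cite{Gra07} treated quadratic twists of hyperelliptic curves under the $abc$ conjecture. The closest general result known to us is due to Bresciani \cite{Bre}. Assuming the weak Bombieri--Lang conjecture, he shows that a family of geometrically mordellic varieties over $\bP^1$ that is surjective on rational points has a section. The geometric model for all such statements is the theorem of Graber, Harris, Mazur and Starr \cite{GHMS05}: a complex family with sections over all curves of its base contains a subfamily with rationally connected fibres.

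\subsection{Applications}

For hyperbolic fibres, only ordinary sections remain. The following corollary applies to families of curves of genus at least two, and to families of varieties with ample cotangent bundle.

\begin{cor}\label{cor:hyp}
In the setting of Theorem~\ref{thm:main}, assume that the generic fibre of $f$ acquires no positive-dimensional special subvariety over any field extension. Then, for all $b\in\bP^N(k)$ outside a sparse set, $X_b(k)$ lies in the Zariski closure of the union of the rational sections of $f$.
\end{cor}

A morphism $X\to B$ of $k$-varieties is \emph{arithmetically surjective} if $X(L)\to B(L)$ is onto for every finite extension $L/k$. Graber, Harris, Mazur and Starr \cite{GHMS04} asked what this property implies geometrically, with rationally connected subfamilies as the candidate explanation. We obtain special subfamilies, over any base.

\begin{thm}\label{thm:surj}
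Assume Vojta's inequality over $k\subset\bC$. Let $X\to B$ be arithmetically surjective, where $B$ is geometrically integral of positive dimension. Then $X_{\bC(B)}$ contains a geometrically integral, special subvariety.
\end{thm}

The next theorem is a Poonen--Voloch statement on an arbitrary ambient variety.

\begin{thm}\label{thm:forms}
Assume Vojta's inequality over $k$. Let $V\subseteq\bP^M_k$ be any closed subvariety of dimension $n\ge1$, and let $d\ge2n$. Then the hypersurfaces of degree $d$ that contain a point of $V(k)$ form a sparse set.
\end{thm}

\begin{rem}[The Brauer--Manin principle]
Take $V=\bP^n_{\bQ}$, with $n\ge4$. A positive proportion of hypersurfaces are everywhere locally soluble, and the smooth ones are simply connected with constant Brauer group, \cite[Thm.~3.6 and App.~A]{PV04}. For $d\ge 2n$, almost all of these therefore violate the Hasse principle without any Brauer--Manin obstruction. The first conditional hypersurfaces with this property are due to Sarnak and Wang \cite{SW}.

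We do not settle the range $n+2\le d<2n$ of the Poonen--Voloch conjecture. There, Theorem~\ref{thm:main} reduces the conjecture to a statement of complex geometry, namely that the universal hypersurface has no special section.
\end{rem}

\subsection{An orbifold version of Hilbert's irreducibility theorem}

Like \cite{KPS}, we pass from rational points on a variety to integral points on an orbifold base. The diophantine statement that we need reads as follows, in loose terms.

\begin{thm}[Orbifold Hilbert irreducibility (= Theorem~\ref{thm:hit})]
Assume Vojta's inequality. Let $W\to\bP^N$ be a family of orbifolds of general type. If the orbifold integral points in every dense open subset of $W$ have large image, then $W$ is birational over $\bP^N$ to a product.
\end{thm}

\subsection{Height bounds on fibred powers}

A large set contains many points that are congruent modulo a large prime. Tuples of such points have a large intersection with the exceptional divisor of a blown-up diagonal, and Vojta's inequality restricts this. The difficulty is that the tuples may all lie in the exceptional set of the inequality. We handle it by trapping the points in subvarieties of the smallest possible dimension, which are allowed to move. The height of their parameter then enters the estimate only once, however many points are used.

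Several ideas come from earlier work. Fibred powers were brought into diophantine geometry by Caporaso--Harris--Mazur \cite{CHM}; see also \cite{Abr97}. Vojta's inequality on blow-ups was applied to congruences by Silverman \cite{Sil05}, and to point counting by McKinnon \cite{McK11}. The use of ascending chain conditions at a pseudo-effective threshold in Section~\ref{sec:threshold} follows Demailly--Hacon--P\u{a}un and Gongyo \cite{DHP,Gon15}.

\section{Notation and global assumptions}

\subsection{Global assumptions}

The letter $k$ denotes a number field, and $N\ge1$. Varieties are integral and quasi-projective. A $k$-variety has only countably many closed subsets. Finite unions of sparse sets are sparse, and thin sets are sparse by \cite[\S13.1, Thm.~3]{Serre}. For a variety with a given morphism to $\bP^N$, the letter $H$ denotes the pull-back of a hyperplane.

\subsection{Heights and Vojta's inequality}

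Heights $h$ are absolute and logarithmic. On a quasi-projective variety, they are taken with respect to a fixed embedding. Every morphism $\varphi$ of such varieties satisfies $h(\varphi(x))=O(h(x)+1)$.

For a finite place $v$ with residue field of order $Nv$, set $w_v:=(\log Nv)/[k:\bQ]$. Let $D$ be an effective $\bQ$-divisor on a smooth projective $k$-variety $Y$, and let $y\in Y(k)$ lie outside its support. We write $n_v(D,y)$ for their intersection multiplicity at $v$ in an integral model. Outside a finite set of places that does not depend on $y$, these numbers are independent of the model and compatible with pull-back. We have
\[
\sum_v n_v(D,y)\,w_v\le h_D(y)+O(1),
\qquad\text{and we set}\qquad
N^{(1)}(D,y):=\sum_{n_v(D,y)>0}w_v .
\]

\begin{hyp}[Vojta's inequality for rational points, \cite{Voj98}]\label{hyp:vojta}
Let $Y$ be a smooth, projective, geometrically integral $k$-variety, $D$ a reduced snc divisor, $A$ an ample divisor, and $\varepsilon>0$. Then there is a dense open $U\subseteq Y\setminus D$ such that all $y\in U(k)$ satisfy
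\[
h_{K_Y+D}(y)\le N^{(1)}(D,y)+\varepsilon\, h_A(y)+O(1).
\]
\end{hyp}

\subsection{Special varieties}\label{ssec:special}

A smooth projective variety $V$ over an algebraically closed field of characteristic zero is \emph{special} if, for every $p\ge1$, no invertible subsheaf of $\Omega^p_V$ has Iitaka dimension $p$. A geometrically integral variety is special if a smooth projective model over the algebraic closure is. Images of special varieties under dominant rational maps are special, because such subsheaves pull back.

\begin{fact}[{The core, \cite[Thms.~2.26, 3.3 and 5.8]{Cam04}}]\label{fact:core}
Let $V$ be a smooth, projective, geometrically integral variety over a finitely generated field $K$ of characteristic zero. There is a dominant rational map $c:V\dashrightarrow C$ over $K$ with geometrically integral, special generic fibre, such that the saturation of $c^*\omega_C$ in $\Omega_V^{\dim C}$ has Iitaka dimension $\dim C$. \qed
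\end{fact}

Campana works over $\bC$. The core is unique up to birational equivalence, and hence invariant under $\operatorname{Aut}(\bC/K)$, so it descends to $K$.

\subsection{Positivity and toroidal models}

\begin{fact}[{Positivity of relative canonical divisors, \cite{BP08}, \cite[Thm.~3.4]{CP19}}]\label{fact:pos}
Let $p:Y\to S$ be a surjective morphism of smooth projective varieties in characteristic zero, with geometrically connected generic fibre. Let $\Delta$ be a $\bQ$-divisor on $Y$ with snc support and coefficients in $[0,1]$. If $K_Y+\Delta$ is pseudo-effective on the generic fibre, then $K_Y+\Delta-p^*K_S$ is pseudo-effective. \qed
\end{fact}

\begin{fact}[{Toroidal models, \cite[Thm.~1.1]{ADK}}]\label{fact:tor}
Let $g:Z\to W$ be a surjective morphism of smooth projective $k$-varieties, and let $\Theta\subsetneq W$ be closed. There are smooth projective modifications $Z'\to Z$ and $W'\to W$, a morphism $g':Z'\to W'$ lifting $g$, and reduced snc divisors $D\subset W'$ and $D_{Z'}\supseteq (g')^{-1}(D)$ such that the following holds.
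\begin{enumerate}
\item The sheaf $(g')^*\Omega^1_{W'}(\log D)$ is a subbundle of $\Omega^1_{Z'}(\log D_{Z'})$.
\item The divisor $D$ contains the preimage of $\Theta$ and the exceptional divisors of $W'\to W$. \qed
\end{enumerate}
\end{fact}

To obtain (b), enlarge $\Theta$ so that $g$ is smooth away from it, and apply \cite{ADK} with the closed subset $g^{-1}(\Theta)$. Then $Z'\setminus D_{Z'}$ is an open subset of $Z\setminus g^{-1}(\Theta)$ that is smooth and surjective over $W'\setminus D$. Hence $W'\setminus D$ maps smoothly to $W\setminus\Theta$.

\part{Hilbert irreducibility for integral points on orbifolds}

\section{Main results}

\subsection{Setup}

\begin{setting}[Family of orbifolds of general type]\label{set:orb}
Let $W$ be a smooth projective $k$-variety, and let $f:W\to\bP^N$ be a surjective morphism with geometrically integral generic fibre. Let $D=\sum D_i$ be a reduced snc divisor, and let $G=\sum g_iD_i$ with $g_i\in(0,1]\cap\bQ$. Set $\Delta:=D-G$, and assume that $K_W+\Delta$ is big on the generic fibre of $f$. Fix a finite set $\Sigma$ of places and an integral model away from $\Sigma$.
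\end{setting}

\begin{defn}[Weak $\cC$-points]
A point $x\in(W\setminus D)(k)$ is a \emph{weak $\cC$-point} if, for all finite $v\notin\Sigma$,
\begin{equation}\label{eq:weak}
n_v(D,x)>0\quad\Longrightarrow\quad n_v(G,x)\ge1 .
\end{equation}
\end{defn}

This is the notion of Abramovich--V\'arilly-Alvarado \cite{AVA}. If $g_i=1/m_i$, it includes the points that meet each $D_i$ with multiplicity zero or at least $m_i$.

\subsection{The irreducibility theorem}

\begin{thm}[Orbifold Hilbert irreducibility]\label{thm:hit}
In Setting~\ref{set:orb}, assume Hypothesis~\ref{hyp:vojta}. Suppose that the weak $\cC$-points in every dense open subset of $W$ have large image in $\bP^N(k)$. Then $W$ is birational over $\bP^N$ to $T\times\bP^N$, for some $k$-variety $T$.
\end{thm}

By Fact~\ref{fact:pos}, the divisor $K_W+\Delta+(N+1)H$ is pseudo-effective. Theorem~\ref{thm:hit} follows at once from the next two propositions, which ask whether the coefficient $N+1$ can be lowered.

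\begin{prop}[Counting]\label{prop:count}
In Setting~\ref{set:orb}, assume Hypothesis~\ref{hyp:vojta}. If $K_W+\Delta+aH$ is pseudo-effective for some $a<N+1$, then the weak $\cC$-points in some dense open subset of $W$ have sparse image.
\end{prop}

\begin{prop}[Extremal families]\label{prop:threshold}
In Setting~\ref{set:orb}, assume that $K_W+\Delta+aH$ is not pseudo-effective for any $a<N+1$. Then $W$ is birational over $\bP^N$ to $T\times\bP^N$, for some $k$-variety $T$.
\end{prop}

\section{Height bounds on fibred powers --- proof of Proposition~\ref*{prop:count}}\label{sec:count}

We suppose that the weak $\cC$-points in every dense open set have large image, and derive a contradiction. Choose a rational $\tau\in(0,1)$ such that $K_W+\Delta+(N+\tau)H$ is pseudo-effective.

\subsection*{Step 1, a first height bound}

Let $A$ be ample on $W$. For $M\gg0$ the divisor $K_W+\Delta+MH$ is big. It is therefore $\bQ$-linearly equivalent to the sum of $2\varepsilon A$ and an effective divisor, for some $\varepsilon>0$. By \eqref{eq:weak}, weak $\cC$-points satisfy $N^{(1)}(D,x)\le h_G(x)+O(1)$. Hypothesis~\ref{hyp:vojta} gives $h_{K_W+\Delta}(x)\le\varepsilon h_A(x)+O(1)$ on a dense open set. Consequently, the weak $\cC$-points in a dense open $U_0\subseteq W$ satisfy
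\begin{equation}\label{eq:poly}
h_A(x)=O\bigl(h(f(x))+1\bigr).
\end{equation}

\subsection*{Step 2, runs}

Choose a point of $\bP^N(k)$ near which $f$ is smooth and $D$ is relatively snc. After a change of coordinates, it is $[e]$, where $e=(1,0,\dots,0)$. Let $\pi:Y\to W$ be the blow-up of $f^{-1}([e])$, with exceptional divisor $F$. If $N=1$, this means that $Y=W$ and that $F$ is the fibre. Projection from $[e]$ gives a morphism $\lambda:Y\to\bP^{N-1}$. Write
\[
\Lambda:=\lambda^*\sO(1)=H-F,\qquad D_Y:=\pi^*D+F,\qquad G_Y:=\pi^*G .
\]
The divisor $D_Y$ is reduced and snc. Since $K_Y=\pi^*K_W+(N-1)F$, the divisor
\begin{equation}\label{eq:psefY}
K_Y+D_Y-G_Y+\tau H+N\Lambda=\pi^*\bigl(K_W+\Delta+(N+\tau)H\bigr)
\end{equation}
is pseudo-effective.

\begin{defn}[Runs and full sequences]
A \emph{run of length $L$} consists of a vector $b=(b_0,\dots,b_N)\in\sO_k^{N+1}$ with $b_1\ne0$, an integer $q\ge1$, a set $J\subseteq\{0,\dots,L\}$ and points $y_j\in(Y\setminus D_Y)(k)$ for $j\in J$, such that $\pi(y_j)$ is a weak $\cC$-point over $[b+jqe]$.

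A sequence of runs, indexed by $\nu$, is \emph{full} if the following holds.
\begin{enumerate}
\item We have $L_\nu\to\infty$ and $\#J_\nu=L_\nu^{1-o(1)}$.
\item The heights of $q_\nu$, of the coordinates of $b_\nu$ and of the points $y_{\nu,j}$ are $O(\log L_\nu)$, uniformly in $j$.
\item The points are \emph{generic}: any given proper closed subset of $Y$ contains none of the $y_{\nu,j}$ once $\nu$ is large.
\end{enumerate}
\end{defn}

\begin{claim}
There exists a full sequence of runs.
\end{claim}

\begin{proof}
Choose dense open sets $U_1\supseteq U_2\supseteq\cdots$ of $Y$ such that every dense open set contains one of them. Assume that $U_1$ lies in $\pi^{-1}(U_0)\setminus D_Y$ and does not meet the preimage of the hyperplane $\{b_1=0\}$. For each $\nu$ there are arbitrarily large $B$ such that at least $B^{(N+1)[k:\bQ]-1/\nu}$ points of multiplicative height at most $B$ lift to weak $\cC$-points in $\pi(U_\nu)$.

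Fix a $\bZ$-basis of $\sO_k^{N+1}$ that contains $e$. By finiteness of the class number and the unit theorem, each of these points has a representative whose coordinates in this basis are $O(B)$. The resulting box is covered by $O(B^{(N+1)[k:\bQ]-1})$ segments in the direction $e$, of length $L\asymp B$. One of them contains $\gg B^{1-1/\nu}$ representatives. This gives a run with $q=1$, whose heights are bounded by \eqref{eq:poly}.
\end{proof}

\subsection*{Step 3, a frame of minimal dimension}

\begin{defn}[Frames]
A \emph{frame of dimension $r$} for a full sequence consists of a $k$-variety $S$, a closed subset $\cY\subseteq S\times Y$ whose fibres over $S$ have dimension at most $r$, and points $s_\nu\in S(k)$ of height $O(\log L_\nu)$, such that $(s_\nu,y_{\nu,j})\in\cY$ for all $\nu$ and $j$.
\end{defn}

Every full sequence has a frame of dimension $\dim Y$, with $S$ a point. From now on, \emph{let $r$ be the least dimension of any frame for any full sequence}.

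\begin{claim}\label{claim:frame}
There exist a full sequence, a smooth affine $k$-variety $S$, a smooth projective morphism $p:\cY\to S$ with geometrically connected fibres of dimension at most $r$, a dominant morphism $u:\cY\to Y$ and a morphism $t:\cY\to\bP^1$, with the following properties.
\begin{enumerate}
\item There are points $s_\nu\in S(k)$ and $z_{\nu,j}\in\cY_{s_\nu}(k)$, of height $O(\log L_\nu)$, with $u(z_{\nu,j})=y_{\nu,j}$ and $t(z_{\nu,j})=j$. The $z_{\nu,j}$ are generic in $\cY$.
\item The divisor $\cD:=(u^*D_Y)_{\red}$ is relatively snc over $S$.
\item There is a monic polynomial $R\in\sO(S)[t]$ such that $(p,t)$ is smooth, and $\cD$ is relatively snc, over the open set $\{R\ne0\}\subseteq S\times\bA^1$.
\item Let $\cG$ be the coefficientwise minimum of $u^*G_Y$ and $\cD$. Then the divisor $K_{\cY}+\cD-\cG+\tau\, t^*\sO(1)$ is pseudo-effective on the generic fibre of $p$.
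\end{enumerate}
\end{claim}

\begin{proof}
Start with a frame of dimension $r$. Replace $S$ by its product with the variety $\{(b,q):b_1q\neq0\}$, replace $s_\nu$ by $(s_\nu,b_\nu,q_\nu)$, and impose on $\cY$ the closed condition $\lambda(y)=[b_1:\dots:b_N]$. The equation $f(\pi(y))=[b+tqe]$ then defines a morphism $t:\cY\to\bP^1$. On the fibres over $S$, the divisor $\Lambda$ is trivial and $H$ agrees with $t^*\sO(1)$.

Consider the closed subsets of $\cY$ that are frames for some full sequence obtained from ours by passing to a subsequence and shrinking the sets $J_\nu$. Replace $\cY$ by a minimal such subset, and the sequence accordingly. Any given proper closed subset of $\cY$ now contains fewer than half of the points of the $\nu$-th run, once $\nu$ is large. In particular, $\cY$ is irreducible. Enumerating the proper closed subsets and removing fewer than half of the points from each run, we make the points generic in $\cY$. As $\cY$ has dense rational points, it is geometrically integral.

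Replace $S$ by the image of $\cY$. Resolve the singularities of $\cY$ and take the Stein factorisation $\cY\to S'\to S$. For large $\nu$, the points lift to the resolution. The fibres of $S'\to S$ have bounded cardinality, so a fixed positive proportion of each run lies over a single point of $S'(k)$. Keep these points and replace $S$ by $S'$. All new points are images of old ones under fixed rational maps, so their heights remain $O(\log L_\nu)$.

By genericity we may shrink $S$ freely, at the cost of discarding finitely many runs. Generic smoothness then makes $S$ smooth and affine, makes $p$ smooth, and gives (b) and (c). The projection $u$ is dominant because the $y_{\nu,j}$ are generic.

It remains to prove (d). On the generic fibre $\Phi$ of $p$ there is an exact sequence
\[
0\to\sO_\Phi^{\oplus\dim S}\to\Omega^1_{\cY}(\log\cD)|_\Phi\to\Omega^1_\Phi(\log\cD)\to0 .
\]
Since $u$ is dominant, $\sE:=u^*\Omega^1_Y(\log D_Y)|_\Phi$ injects into the middle term. Since $\Phi$ is generically finite over its image in $Y_{k(S)}$, the image of $\sE$ in the right-hand term has full rank. The kernel of the map to that term is a subsheaf of a trivial bundle, so the dual of its determinant has a non-zero section. Taking determinants, we find that
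\[
K_\Phi+\cD-u^*(K_Y+D_Y)
\]
is linearly equivalent to an effective divisor on $\Phi$. The pull-back of \eqref{eq:psefY} under the dominant map $\Phi\to Y$ is pseudo-effective, and $\cG\le u^*G_Y$. This gives (d).
\end{proof}

Fix these data. Embed $S$ as a closed subvariety of an affine space, and enlarge $\Sigma$ so that all the data spread out over the $\Sigma$-integers. Call a finite place $v$ \emph{bad for $\nu$} if $v\in\Sigma$, if $s_\nu$ is not $v$-integral, or if $v$ divides $(b_\nu)_1$. Then
\begin{equation}\label{eq:bad}
\sum_{v\text{ bad for }\nu}w_v=O(\log L_\nu).
\end{equation}
At every other finite place, $z_{\nu,j}$ is an integral point of $\cY$, and $y_{\nu,j}$ does not meet $F$. So \eqref{eq:weak} gives
\begin{equation}\label{eq:weak2}
n_v(\cD,z_{\nu,j})>0\quad\Longrightarrow\quad n_v(\cG,z_{\nu,j})\ge1 .
\end{equation}
Passing from $u^*G_Y$ to $\cG$ does no harm here. A component whose coefficient has been lowered still has coefficient one, so meeting it already gives the conclusion.

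\subsection*{Step 4, congruent tuples are generic}

Fix $\theta\in(\tau,1)$. By \eqref{eq:bad}, only $O(\log L_\nu)$ primes lie under bad places. For large $\nu$, we can therefore choose a prime $\ell_\nu\in[L_\nu^\theta,2L_\nu^\theta]$ with no bad place above it.

At most $[k:\bQ]\cdot\deg R$ residue classes $a$ modulo $\ell_\nu$ have the property that $R(s_\nu,a)$ is a non-unit at some place above $\ell_\nu$. Together, they contain $O(L_\nu^{1-\theta})$ elements of $J_\nu$. Some other class $a_\nu\in\{0,\dots,\ell_\nu-1\}$ therefore contains at least $\#J_\nu/(2\ell_\nu)$ elements. Set
\[
P_\nu:=\{z_{\nu,j}\;:\;j\in J_\nu,\ j\equiv a_\nu\bmod\ell_\nu\}.
\]
The points $u(P_\nu)$ form a run of length $\lfloor L_\nu/\ell_\nu\rfloor$, with vector $b_\nu+a_\nu q_\nu e$ and step $q_\nu\ell_\nu$. Since $\theta<1$, these shorter runs again form a full sequence.

Write $\cY^m$ for the $m$-fold fibred power of $\cY$ over $S$, so that $\cY^0=S$.

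\begin{claim}\label{claim:generic}
Let $m\ge1$ and let $\cZ\subsetneq\cY^m$ be closed. Then $P_\nu^m\not\subseteq\cZ$ for all large $\nu$.
\end{claim}

\begin{proof}
For $0\le i\le m$, let $\cZ_i\subseteq\cY^i$ be the set of points whose entire preimage under the projection $\cY^m\to\cY^i$ lies in $\cZ$. The projections are open, so the $\cZ_i$ are closed. We have $\cZ_0\ne S$, so $s_\nu\notin\cZ_0$ for large $\nu$.

Suppose that $P_\nu^m\subseteq\cZ$ for infinitely many $\nu$. For each such $\nu$, let $i\ge1$ be least with $P_\nu^i\subseteq\cZ_i$. Pass to a subsequence on which $i$ is constant, and choose $\sigma_\nu\in P_\nu^{i-1}\setminus\cZ_{i-1}$, where $P_\nu^0:=\{s_\nu\}$. The points $\sigma_\nu$ have height $O(\log L_\nu)$.

Over $S^+:=\cY^{i-1}\setminus\cZ_{i-1}$, the fibres of $\cZ_i$ are proper closed subsets of fibres of $p$. They thus have dimension at most $r-1$. The fibre over $\sigma_\nu$ contains $P_\nu$. Applying $u$ to the last factor, we obtain a closed subset of $S^+\times Y$ that is a frame of dimension $r-1$ for the shorter runs. This contradicts the choice of $r$.
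\end{proof}

\subsection*{Step 5, end of proof}

Fix a smooth projective compactification $\overline S$ of $S$, and let $m\ge3$. In what follows, \emph{the constants $C_1$ and $C_2$ do not depend on $m$}. The terms $O(1)$ may depend on everything except $\nu$ and the chosen tuple.

Choose a smooth projective compactification $Y_m$ of $\cY^m$ on which $p$ and the functions $t_i:=t\circ\operatorname{pr}_i$ extend to morphisms to $\overline S$ and $\bP^1$. Let $D_m$ and $G_m$ be the closures of $\sum_i\operatorname{pr}_i^*\cD$ and $\sum_i\operatorname{pr}_i^*\cG$. We may assume that $D_m$ is snc. The generic fibre of $Y_m\to\overline S$ is a power of the generic fibre of $p$. Represent each $t_i^*\sO(1)$ by a general fibre of $t_i$. Claim~\ref{claim:frame}(d) and Fact~\ref{fact:pos} then show that
\begin{equation}\label{eq:psefm}
K_{Y_m}+D_m-G_m+\tau\sum_{i=1}^m t_i^*\sO(1)-p^*K_{\overline S}
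\quad\text{is pseudo-effective.}
\end{equation}

Let $Y_m^\circ\subseteq\cY^m$ be the open set where every $t_i$ is finite and every $R(s,t_i)$ is non-zero. By Claim~\ref{claim:frame}(c), the locus $\{t_1=\dots=t_m\}$ in $Y_m^\circ$ is smooth of codimension $m-1$, and transversal to all strata of $D_m$. Choose a smooth projective modification $\rho:Y'\to Y_m$ that restricts over $Y_m^\circ$ to the blow-up of this locus, and for which $D':=(\rho^*D_m)_{\red}$ is snc. Let $E$ be the closure of the exceptional divisor over $Y_m^\circ$. The logarithmic ramification formula gives
\begin{equation}\label{eq:ram}
K_{Y'}+D'=\rho^*(K_{Y_m}+D_m)+(m-2)E+(\text{effective}).
\end{equation}

Let $A'$ be ample on $Y'$, and let $\varepsilon>0$ be rational. By Claim~\ref{claim:generic}, for large $\nu$ there is a tuple $z\in P_\nu^m$ outside any proper closed set specified in advance. We view $z$ as a point of $Y'$, and write $L=L_\nu$ and $\ell=\ell_\nu$. We may then use the following four estimates.

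First, $z$ is an integral point of $Y_m^\circ$ at each place $v$ above $\ell$, and $t_i(z)\equiv t_1(z)\bmod\ell$ for all $i$. Once $\ell$ is large, this gives $n_v(E,z)\ge v(\ell)$. Hence
\[
h_E(z)\ge\log\ell-O(1)\ge\theta\log L-O(1).
\]
Second, \eqref{eq:bad} and \eqref{eq:weak2} give
\[
N^{(1)}(D',z)\le h_{G_m}(z)+C_1\log L+O(1).
\]
Indeed, the bad places are the same for all $m$ coordinates of $z$, and each is counted only once.

Third, the pull-back of the divisor \eqref{eq:psefm} becomes $\bQ$-linearly equivalent to an effective divisor after adding $\varepsilon A'$. Since $h(t_i(z))\le\log L$ and $h(s_\nu)=O(\log L)$, we obtain
\[
h_{K_{Y_m}+D_m}(z)-h_{G_m}(z)\ge-(\tau m+C_2)\log L-\varepsilon h_{A'}(z)-O(1).
\]
Fourth, Hypothesis~\ref{hyp:vojta} for $(Y',D')$, combined with \eqref{eq:ram}, gives
\[
h_{K_{Y_m}+D_m}(z)+(m-2)h_E(z)\le N^{(1)}(D',z)+\varepsilon h_{A'}(z)+O(1).
\]
Together, these estimates yield
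\[
(m-2)\,\theta\log L\le(\tau m+C_1+C_2)\log L+2\varepsilon h_{A'}(z)+O(1).
\]
Since $\theta>\tau$, we can choose $m$ with $(m-2)\theta\ge\tau m+C_1+C_2+2$. On the locus where $\rho$ is an isomorphism, we have $h_{A'}(z)\le C_3\log L$, with $C_3$ independent of $\varepsilon$. Choosing $\varepsilon\le1/(2C_3)$ gives $\log L_\nu=O(1)$, which is absurd. Proposition~\ref{prop:count} follows. \qed

\section{Extremal families --- proof of Proposition~\ref*{prop:threshold}}\label{sec:threshold}

\subsection*{Step 1, a Mori fibre space}

Let $\Gamma$ be the sum of $2(N+1)$ general members of $f^*|\sO(1)|$, divided by $2(N+1)$. Then $\Gamma\sim_{\bQ}H$, and the pair $(W,\Delta+(N+1)\Gamma)$ is klt. Choose positive rational numbers $a_i$ increasing strictly to $N+1$.

The divisor $K_W+\Delta+a_i\Gamma$ is not pseudo-effective. By \cite[Cor.~1.3.3]{BCHM}, it has a minimal model programme that ends with a Mori fibre space $W_i\to T_i$. We run this programme over $k$; see \cite{Pro21} for the passage to non-closed fields. Write $\Delta_i$ and $\Gamma_i$ for the push-forwards of $\Delta$ and $\Gamma$.

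The divisor $K_{W_i}+\Delta_i+a_i\Gamma_i$ is anti-ample over $T_i$, while $K_{W_i}+\Delta_i+(N+1)\Gamma_i$ is pseudo-effective. As the relative Picard number is one, $\Gamma_i$ is relatively ample, and there is a number $c_i\in(a_i,N+1]$ with
\[
K_{W_i}+\Delta_i+c_i\Gamma_i\equiv_{T_i}0 .
\]

The log canonical threshold of $\Gamma_i$ with respect to $(W_i,\Delta_i)$ exceeds $a_i$. In fixed dimension and for fixed coefficients, such thresholds satisfy the ascending chain condition, \cite[Thm.~1.1]{HMX}. They are therefore at least $N+1$ for large $i$. Next, the set $\{c_i\}$ satisfies the descending chain condition. By \cite[Thm.~1.5]{HMX}, numerically trivial projective log canonical pairs of bounded dimension, with coefficients in such a set, involve only finitely many coefficients. Applied to the geometric generic fibres, this gives $c_i=N+1$ for large $i$.

Fix one such $i$ and set $T:=T_i$. Let $\Phi$ be the geometric generic fibre of $W_i\to T$. Choose $N+1$ general members of $f^*|\sO(1)|$, and let $H_0,\dots,H_N$ be the divisors they induce on $\Phi$. These are linearly equivalent, ample $\bQ$-Cartier divisors. The pair $(\Phi,\Delta_\Phi)$ is klt, and
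\begin{equation}\label{eq:triv}
K_\Phi+\Delta_\Phi+H_0+\dots+H_N\equiv0 .
\end{equation}

\subsection*{Step 2, absence of base points}

\begin{claim}\label{claim:bpf}
The divisors $H_0,\dots,H_N$ have no common point.
\end{claim}

\begin{proof}
Let $\wtilde W$ be a common log resolution of $(W,\Delta)$ and $(W_i,\Delta_i)$, chosen before the $H_j$. There is a boundary $\wtilde\Delta$, with coefficients in $[0,1)$, such that $K_{\wtilde W}+\wtilde\Delta$ is the sum of the pull-back of $K_W+\Delta$ and an effective exceptional divisor. In particular, $K_{\wtilde W}+\wtilde\Delta+(N+1)H$ is pseudo-effective.

Restrict to the geometric generic fibre over $T$. We obtain a log resolution $\mu:\wtilde\Phi\to\Phi$. The strict transforms $\wtilde H_j$ are general members of a free linear system and have no common point. Together with $\wtilde\Delta$ and the exceptional locus, they form an snc divisor. Define $\Theta$ by
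\[
K_{\wtilde\Phi}+\Theta+\sum\wtilde H_j=\mu^*\Bigl(K_\Phi+\Delta_\Phi+\sum H_j\Bigr).
\]
The divisor $\wtilde\Delta|_{\wtilde\Phi}-\Theta$ is $\mu$-exceptional. By \eqref{eq:triv}, it is numerically equivalent to $K_{\wtilde\Phi}+\wtilde\Delta+\sum\wtilde H_j$, and hence pseudo-effective. A pseudo-effective exceptional divisor is effective, by a result of Lazarsfeld \cite[Cor.~13]{KL09}. All coefficients of $\Theta$ are therefore less than one.

It follows that $(\Phi,\Delta_\Phi+\sum H_j)$ is log canonical, and that its log canonical centres are the images of the strata of $\sum\wtilde H_j$. An intersection of log canonical centres is a union of such centres, \cite[Thm.~9.1]{Fuj11}. If $\bigcap H_j$ were non-empty, it would thus contain $\mu(Q)$ for some stratum $Q$. However, $Q$ is not contained in the exceptional locus, by the snc property, and it is not contained in all of the $\wtilde H_j$. Hence $\mu(Q)$ is not contained in all of the $H_j$.
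\end{proof}

\subsection*{Step 3, end of proof}

By Claim~\ref{claim:bpf}, the map $f$ induces a morphism $\varphi:\Phi\to\bP^N$ with $\varphi^*\sO(1)=\sO_\Phi(H_0)$. As $H_0$ is ample, $\varphi$ is finite, and $1\le\dim\Phi\le N$. Equation~\eqref{eq:triv} and Kawamata--Viehweg vanishing give
\[
\chi(\Phi,\sO_\Phi)=1\qquad\text{and}\qquad\chi\bigl(\Phi,\sO_\Phi(-jH_0)\bigr)=0\quad\text{for }1\le j\le N .
\]
The Hilbert polynomial of $H_0$ has degree at most $N$, so it equals $\binom{x+N}{N}$. Hence $\dim\Phi=N$ and $H_0^N=1$, so that $\varphi$ is birational. The map $W\dashrightarrow T\times\bP^N$ is then birational as well. This proves Proposition~\ref{prop:threshold}, and with it Theorem~\ref{thm:hit}. \qed

\part{Rational points in families}

\section{The core of a family --- proof of Theorem~\ref*{thm:main}}

\subsection{An orbifold structure on the core}

The map from a variety to its orbifold base need not be an orbifold morphism \cite{Bar26}. We therefore read off the multiplicities from pluricanonical forms on a toroidal model.

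\begin{prop}\label{prop:core}
Let $Z$ be a smooth projective $k$-variety, and let $f:Z\to\bP^N$ be a surjective morphism whose generic fibre is geometrically integral and not special. Then there exist data $(W,D,G,\Sigma)$ as in Setting~\ref{set:orb} and a dominant rational map $g:Z\dashrightarrow W$ over $\bP^N$ such that the following holds.
\begin{enumerate}
\item The generic fibre of $g$ is geometrically integral and special.
\item The map $g$ sends all $k$-points in a dense open subset of $Z$ to weak $\cC$-points.
\end{enumerate}
\end{prop}

\begin{proof}
We may replace $Z$ by any smooth projective modification. Write $K:=k(\bP^N)$ and apply Fact~\ref{fact:core} to $Z_K$. We obtain a morphism $g:Z\to W$ of smooth projective varieties over $\bP^N$ that induces the core over $K$. It satisfies (a). Set $n:=\dim W$.

\smallskip\noindent\emph{Step 1, pluricanonical forms.}
Fix one hyperplane, and let $H$ denote its pull-back. For positive integers $m$ and $M$, let $\mathcal V$ be the space of rational $m$-canonical forms $\sigma$ on $W$ such that $g^*\sigma$ is a regular section of $(\Omega^n_Z)^{\otimes m}\otimes\sO_Z(MH)$. This space is unchanged when $Z$ and $W$ are replaced by smooth projective modifications.

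For suitable $m$ and $M$, the space $\mathcal V$ defines a generically finite map on $W$. To see this, note that every section of a power of the saturation in Fact~\ref{fact:core} is the pull-back of a rational pluricanonical form on $W_K$. Indeed, its ratio with any such pull-back is regular on the general fibre of $g$, and so is constant there. By Fact~\ref{fact:core}, finitely many of these forms, of a common degree $m$, define a generically finite map on $W_K$. Multiply them by the $m$-th power of a volume form on $\bA^N$, the complement of the chosen hyperplane. The pull-backs to $Z$ have poles only along divisors that do not dominate $\bP^N$. Multiplication by a polynomial removes all poles outside $H$. For $M\gg0$, the resulting forms and their products with the coordinates of $\bA^N$ lie in $\mathcal V$, as required.

\smallskip\noindent\emph{Step 2, a toroidal model.}
Resolve the linear system defined by $\mathcal V$, and then apply Fact~\ref{fact:tor}. We may thus assume that $g:(Z,D_Z)\to(W,D)$ satisfies Fact~\ref{fact:tor}(a), and that
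\[
\operatorname{div}\sigma=B+\Gamma_\sigma\qquad\text{for all non-zero }\sigma\in\mathcal V.
\]
Here $B$ is a fixed divisor, $B$ and $H$ are supported in $D$, and the $\Gamma_\sigma$ form a free and big linear system. Define a $\bQ$-divisor $G'$, supported in $D$, by
\[
mG'=B+mD+MH .
\]
Then $m(K_W+D-G')+MH\sim\Gamma_\sigma$. Hence $K_W+D-G'$ is big on the generic fibre over $\bP^N$.

\smallskip\noindent\emph{Step 3, multiplicities.}
Let $E$ be any component of $g^*D$. We claim that
\begin{equation}\label{eq:mult}
\mult_E g^*G'\ge1 .
\end{equation}
Near the generic point of $g(E)$, choose a basis $\omega_1,\dots,\omega_n$ of $\Omega^1_W(\log D)$ with $\omega_1=d\log x$, where $x$ defines a component of $D$ that contains $g(E)$. The residue of $g^*\omega_1$ along $E$ is a positive integer. After subtracting multiples of $g^*\omega_1$, the other forms $g^*\omega_i$ have zero residue, and so are regular at the generic point of $E$. By Fact~\ref{fact:tor}(a), their restrictions to $E$ are linearly independent. Writing $\omega:=\omega_1\wedge\dots\wedge\omega_n$, we conclude that $g^*\omega$ has a pole of order exactly one along $E$.

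Choose $\sigma$ such that $\Gamma_\sigma$ does not contain $g(E)$. Near the generic point of $g(E)$, the function $\sigma/\omega^{\otimes m}$ has divisor $B+mD$. The definition of $\mathcal V$ therefore gives
\[
\mult_Eg^*(B+mD)-m\ge-M\cdot\mult_Eg^*H ,
\]
which is \eqref{eq:mult}.

\smallskip\noindent\emph{Step 4, end of proof.}
Every component of $D$ is dominated by some $E$. By \eqref{eq:mult}, all coefficients of $G'$ along $D$ are thus positive. Let $G$ be the coefficientwise minimum of $G'$ and $D$. Then $(W,D,G)$ is as in Setting~\ref{set:orb}, and \eqref{eq:mult} remains true for $G$. For $z\in Z(k)$ outside $g^{-1}(D)$, and for $v$ outside a fixed finite set $\Sigma$, we have
\[
n_v(G,g(z))=\sum_E(\mult_Eg^*G)\cdot n_v(E,z).
\]
If $g(z)$ meets $D$ at $v$, then $n_v(E,z)\ge1$ for some $E$, and the sum is at least one. This proves (b).
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:main}}

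Call a closed subvariety $Z\subseteq X$ \emph{essential} if $f(U(k))$ is large for every dense open $U\subseteq Z$. If $Z$ is not essential, then its points outside a proper closed subset have sparse image. By Noetherian induction, there are therefore finitely many essential subvarieties $Z_i$ such that $f(X(k)\setminus\bigcup Z_i)$ is sparse. It remains to show that every essential $Z$ is a special subfamily.

Both properties are birational. We may thus assume that $Z$ is smooth and projective, with a morphism to $\bP^N$. This morphism is surjective, and $Z(k)$ is dense. The generic fibre is geometrically integral, for otherwise the Stein factorisation would exhibit $f(Z(k))$ as a thin set.

If the generic fibre is special, we are done. Otherwise, apply Proposition~\ref{prop:core}. Since $Z$ is essential, the weak $\cC$-points in every dense open subset of $W$ have large image. By Theorem~\ref{thm:hit}, the variety $W$ is birational over $\bP^N$ to some $T\times\bP^N$. The set $T(k)$ is dense because $Z(k)$ is dense. The map $g$ thus makes $Z$ a special subfamily. \qed

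\section{Applications --- proofs of Corollary~\ref*{cor:hyp} and of Theorems~\ref*{thm:surj} and~\ref*{thm:forms}}

\subsection{Proof of Corollary~\ref*{cor:hyp}}

Let $Z$ be a special subfamily. The generic fibre of $Z\dashrightarrow T\times\bP^N$ is a special subvariety of a base change of the generic fibre of $f$. By assumption, it is a point. So $Z$ is birational to $T\times\bP^N$, and the rational sections given by $T(k)$ are dense in $Z$. \qed

\subsection{Proof of Theorem~\ref*{thm:surj}}

After shrinking $B$, there is a finite \'etale morphism $B\to B^\circ$ onto a dense open subset of $\bP^N$. Let $X'\to B^\circ$ be the Weil restriction of $X$ along this morphism. Arithmetic surjectivity implies that $X'(k)\to B^\circ(k)$ is onto. By Theorem~\ref{thm:main}, the scheme $X'$ contains a special subfamily.

Embed the field $k(T)$ into $\bC$ over $k$. We obtain a geometrically integral, special variety $Q$ over $\bC(\bP^N)$, with a morphism to $X'$. By the universal property of the Weil restriction, this gives a morphism $Q_{\bC(B)}\to X_{\bC(B)}$. The closure of its image is geometrically integral and special. \qed

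\subsection{Proof of Theorem~\ref*{thm:forms}}

Let $S_d$ be the space of complex forms of degree $d$ on $\bP^M$. By Theorem~\ref{thm:main}, it suffices to exclude a subvariety
\[
\cZ\subseteq\{(y,F)\in V_{\bC}\times S_d\;:\;F(y)=0\}
\]
that dominates $S_d$, with geometrically integral and special generic fibre. Suppose that $\cZ$ exists, and let $r$ be the dimension of that fibre. In this section, $H$ denotes the hyperplane class of $\bP^M$.

\subsection*{Step 1, the case $r\ge1$}

We use the variational argument of Clemens, Ein and Voisin; see \cite{Ein88,Voi96}. Let $V'$ be a resolution of the closure of the image of $\cZ$ in $V_{\bC}$, and set $n':=\dim V'\le n$. Replace $\cZ$ by a resolution that maps to $V'$, and let $\Phi$ be its generic fibre over $S_d$. For divisors on $\Phi$, write $D_1\ge D_2$ if $D_1-D_2$ is linearly equivalent to an effective divisor.

Let $\sM$ be the kernel of the evaluation map $S_d\otimes\sO_\Phi\to\sO_\Phi(dH)$. The sheaf $\sM(H)$ is a quotient of the pull-back of $S_{d-1}\otimes\Omega^1_{\bP^M}(2)$, and so is globally generated. Let $\sK$ be the kernel of the generically surjective map from $T_{\cZ}|_\Phi$ to the pull-back of $T_{V'}$. Differentiating the equation $F(y)=0$ shows that $\sK$ injects into $\sM$. Its corank is $c=n'-1-r$. Since $(\sM/\sK)(H)$ is globally generated, we have $-c_1(\sK)\ge(d-c)H$. As $c_1(T_{\cZ}|_\Phi)=-K_\Phi$, it follows that
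\[
K_\Phi\ge K_{V'}+(d-c)H .
\]
By Kawamata--Viehweg vanishing, $h^0(V',K_{V'}+jH)$ is a non-zero polynomial of degree $n'$ in $j\ge1$. It cannot vanish for all $1\le j\le n'+1$, so $K_{V'}+(n'+1)H\ge0$. Altogether,
\[
K_\Phi\ge(d-2n'+r)H\ge H .
\]
Thus $\Phi$ is of general type and of positive dimension. It is not special, a contradiction.

\subsection*{Step 2, the case $r=0$}

Now $\cZ$ is a rational section, which assigns a zero on $V_{\bC}$ to a general form. Choose coordinates such that $x_0,\dots,x_n$ have no common zero on $V$, and consider Lang's normic form
\[
F_0:=x_0^d+t\,x_1^d+\dots+t^nx_n^d .
\]
Write a point $y\in V(\bC(\!(t)\!))$ with coprime coordinates in $\bC[\![t]\!]$. Then one of $y_0,\dots,y_n$ is a unit. Since $d>n$, the non-zero terms of $F_0(y)$ have pairwise distinct valuations, so $F_0(y)$ has valuation at most $n$. For every $F_1\in S_d$, the form $F_0+t^{n+1}F_1$ therefore has no zero in $V(\bC(t))$.

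Choose $F_1$ such that the value of this form at $t=1$ lies in the domain of the rational section. Pulling back the section gives a zero in $V(\bC(t))$. This contradiction proves Theorem~\ref{thm:forms}. \qed

\end{document}
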